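\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hess}{Hess}

\title[Simple manifolds without convex functions]{Simple Riemannian Manifolds without Convex Functions via the Stability of the Geometric Index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A compact Riemannian manifold is simple if its boundary is strictly convex, all its geodesics reach the boundary, and there are no conjugate points. We show that, in every dimension $n\ge3$, a simple manifold need not admit a strictly convex function, nor a foliation by strictly convex hypersurfaces. In fact, every simple metric is a uniform limit of simple metrics whose convex functions are all constant outside a thin collar of the boundary. We have no uniform bound on the curvature of these metrics; conjugate points are excluded by keeping a curve of Lagrangians inside one chart of the Lagrangian Grassmannian. As an application, we obtain closed Anosov manifolds whose universal covers have only constant convex functions. In the last part of the paper we construct conformally flat simple metrics containing a closed geodesic net ($n\ge3$) or a closed minimal surface ($n\ge6$).
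\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is motivated by a question from the theory of geometric inverse problems. Suppose that $(M,g)$ is a \emph{simple} Riemannian manifold, so that any two of its points are joined by a unique geodesic, which depends smoothly on them. Must $M$ carry a strictly convex function?

Much of the interest of the question comes from Michel's conjecture \cite{Mi}, according to which a simple metric is determined, up to isometry, by the distances between boundary points. The conjecture was proved for surfaces by Pestov and Uhlmann \cite{PU}. In dimension $n\ge3$, the method of Uhlmann and Vasy \cite{UV} and of Stefanov, Uhlmann and Vasy \cite{SUV} recovers the unknown layer by layer, starting from the boundary. It requires a foliation by strictly convex hypersurfaces, and the level sets of a strictly convex function provide one. By \cite{SUV}, an affirmative answer to the question would therefore prove Michel's conjecture for $n\ge3$. The same question arises for harmonic maps, since a harmonic map from a closed manifold is constant if there is a strictly convex function near its image \cite{Go}.

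The answer is affirmative for surfaces; see \cite{BGL}, and also \cite{Bu}. It is affirmative in all dimensions if there are no focal points, or if the curvature is nonnegative. These and other sufficient conditions are collected in \cite[Section~2]{PSUZ}. To our knowledge, the general case has remained open for every $n\ge3$; see the discussions in \cite{PSUZ,PSU}.

Several constructions point in the opposite direction without deciding the matter. Gulliver \cite{Gu} found metrics with focal points but without conjugate points. Kendall's propeller \cite{Ke} is a surface with unique geodesics for which certain convex functions of \emph{two} points do not exist. Bangert and R\"ottgen \cite{BR} constructed a four-dimensional ball with strictly convex boundary and no closed geodesic which contains a trapped geodesic; this ball has no strictly convex function, but it is not simple. The recent preprint \cite{OA} gives a closed three-manifold that has a metric without conjugate points but no metric of nonpositive curvature.

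We show that the answer is negative in every dimension $n\ge3$, and that it fails near every simple metric. Given a simple metric $g$, we construct simple metrics $g_\eps$ which tend uniformly to $g$ and differ from it only in a collar of the boundary of width $3\eps$. For $g_\eps$, every convex function is constant outside the collar of width $2\eps$, and no strictly convex foliation starting at the boundary gets past that collar (Theorem~\ref{thm:main}). These properties survive $C^2$-small perturbations. We also show that a simple metric conformal to the Euclidean one can contain a closed geodesic net if $n\ge3$ (Theorem~\ref{thm:net}), and a closed minimal surface if $n\ge6$ (Theorem~\ref{thm:minimal}). The metrics we construct are not claimed to be counterexamples to Michel's conjecture. They show that it cannot be proved by verifying the foliation condition.

A strictly convex function remains so under $C^1$-small changes of the metric. To destroy it we must therefore make a change that is large at the level of curvature, and the difficulty is to do this without creating conjugate points. Here we use the language of Mercuri, Piccione and Tausk \cite{MPT}. The number of conjugate points along a Riemannian geodesic, its \emph{geometric index}, is the Maslov index of a curve of Lagrangians. It is unchanged as long as this curve is deformed in a suitable way, whatever happens to the curvature. The stability theorem of \cite[Subsection~5.2]{MPT} assumes that the curvature converges uniformly, so it does not apply to our metrics. We use instead a direct estimate, in a setting like that of \cite[Subsection~7.2]{MPT}, where examples are designed in a chart of the Lagrangian Grassmannian, by means of a Riccati equation. Our perturbations act on each geodesic only for a short time near its two ends, and we show that this time is too short for the curve to leave the chart.

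Some of the other ingredients are also familiar. Lemma~\ref{lem:sturm} is the classical Riccati criterion for disconjugacy, and Proposition~\ref{prop:layer} is an estimate of Lyapunov type. The field of Lemma~\ref{lem:field} is small, but its derivative satisfies an open condition, in the spirit of convex integration \cite{Gr}. The weights that balance a Voronoi diagram go back to Maxwell and Minkowski.

The paper is arranged as follows. Section~\ref{sec:prelim} contains the definitions and an elementary obstruction to convexity. Section~\ref{sec:curves} gives the stability results for curves of Lagrangians. In Section~\ref{sec:shear} we construct the metrics $g_\eps$ and study their geodesics. Section~\ref{sec:appl} contains the main theorem and an application to closed manifolds. The conformally flat examples are given in Section~\ref{sec:conf}.

\section{Preliminaries}\label{sec:prelim}

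Manifolds are connected and metrics are smooth, unless otherwise stated. Geodesics have unit speed.

\subsection{The geometrical problem}

Let $K$ be a domain with smooth boundary and outer unit normal $\nu$. The second fundamental form of $\partial K$ is $\II(u,u)=g(\nabla_u\nu,u)$, and $\partial K$ is \emph{strictly convex} if $\II$ is positive definite.

\begin{definition}
A compact Riemannian manifold $(M,g)$ with boundary is \emph{simple} if $\partial M$ is strictly convex, every maximal geodesic has finite length, and no geodesic has a pair of conjugate points.
\end{definition}

This is equivalent to the other usual definitions, and it implies that $M$ is diffeomorphic to a ball \cite[Chapter~3]{PSU}.

A continuous function is \emph{convex} if its restriction to each geodesic is convex. A smooth function is \emph{strictly convex} if its Hessian is positive definite. A \emph{convex foliation} of $M$ consists of a smooth function $\rho:M\to[0,\infty)$ and a number $T>0$ with the following properties: $\rho^{-1}(0)=\partial M$ and, at each point where $\rho<T$, one has $\dd\rho\neq0$ and $\Hess\rho$ is negative definite on $\ker\dd\rho$. We say that it \emph{sweeps} the set $\{\rho<T\}$. The \emph{foliation condition} asks for a convex foliation that sweeps a dense subset of $M$.

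\begin{definition}
A \emph{barrier} is a compact domain $K$ in the interior of $M$, with smooth boundary and connected interior, such that at every point of $\partial K$ there is a tangent vector $u$ with $\II(u,u)<0$.
\end{definition}

\begin{lemma}\label{lem:barrier}
Let $K$ be a barrier. Every convex function defined near $K$ is constant on $K$, and the set swept by any convex foliation is disjoint from $K$.
\end{lemma}

\begin{proof}
Let $x\in\partial K$ and let $u$ be a unit tangent vector with $\II(u,u)<0$. Along the geodesic $\gamma$ with $\dot\gamma(0)=u$, the signed distance from $\partial K$ (negative inside $K$) has first derivative $0$ and second derivative $\II(u,u)$ at $t=0$. Thus $\gamma(t)$ lies in the interior of $K$ for small $t\ne0$.

Let $f$ be convex. If its maximum on $K$ is attained at $x\in\partial K$, then $f$ is constant on the arc just described. So the maximum is always attained at an interior point. For the same reason, $f$ is constant on a small normal ball about any interior maximum point. Since the interior of $K$ is connected, $f$ is constant on $K$.

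Let $(\rho,T)$ be a convex foliation, and suppose that the minimum of $\rho$ on $K$ is less than $T$. At a minimum point $x$ we have $\dd\rho\ne0$, so $x\in\partial K$. The function $\rho\circ\gamma$ has a local minimum at $0$. Hence $\dd\rho(u)=0$ and $\Hess\rho(u,u)\ge0$, a contradiction.
\end{proof}

\subsection{The differential problem}

We view the geodesic flow as the flow on $T^*M$ of the Hamiltonian $H(q,p)=\frac12g^{ij}(q)p_ip_j$. A \emph{Jacobi curve} along a geodesic is a family $\ell(t)$ of Lagrangian subspaces of $T(T^*M)$, along the corresponding orbit, which is carried by the linearized flow. We call $\ell(t)$ \emph{transverse} if it is transverse to the vertical, that is, to the tangent space of the fiber of $T^*M$. Two instants $s\ne t$ are conjugate exactly when the Jacobi curve which is vertical at $s$ is not transverse at $t$.

In canonical coordinates, the linearized equations are
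\[
\dot Q=H_{pq}Q+H_{pp}P,\qquad \dot P=-H_{qq}Q-H_{qp}P,
\]
where $H_{qp}$ is the transpose of $H_{pq}$. A transverse Lagrangian is the graph $P=BQ$ of a symmetric matrix $B$, and this is a chart of the Lagrangian Grassmannian. A Jacobi curve in this chart satisfies
\begin{equation}\label{eq:riccati}
\dot B=-H_{qq}-H_{qp}B-BH_{pq}-BH_{pp}B .
\end{equation}
It stays in the chart for as long as $B$ stays bounded. Transversality does not depend on the coordinates, so we are free to choose them to make the coefficients of \eqref{eq:riccati} small.

\section{Curves of Lagrangians: Stability near the Endpoints}\label{sec:curves}

\subsection{Curves that remain transverse}

A Jacobi curve that remains transverse never meets the Maslov cycle, and this forces the geometric index to vanish.

\begin{lemma}\label{lem:sturm}
If some Jacobi curve along $\gamma:[a,b]\to M$ is transverse on all of $[a,b]$, then $\gamma$ has no pair of conjugate points.
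\end{lemma}

\begin{proof}
Write the Jacobi equation in a parallel orthonormal frame as $J''+RJ=0$. The Jacobi curve is a graph $J'=UJ$, where $U$ is symmetric and $U'+U^2+R=0$. For any Jacobi field $J$, put $Z=J'-UJ$. Then $Z'=-UZ$ and $\langle J,Z\rangle'=|Z|^2$. If $J$ vanishes at two instants, then $Z=0$ between them. Thus $J'=UJ$ there, and $J=0$.
\end{proof}

On a simple manifold such curves can be chosen uniformly.

\begin{lemma}\label{lem:uniform}
Let $(M,g)$ be simple. There is a compact set $\mathcal K$ of transverse Lagrangians, based at unit covectors of $M$, such that every geodesic of $M$ carries a Jacobi curve with values in $\mathcal K$.
\end{lemma}

\begin{proof}
Extend $g$ to a closed manifold containing $M$. Let $z$ be a unit covector of $M$, and let $[a,b]\ni0$ be the maximal interval on which its geodesic $\gamma_z$ stays in $M$. The pairs of conjugate instants form a closed set that stays away from the diagonal. So, for small $\eta>0$, there is no such pair in $[a-2\eta,b+\eta]$. By strict convexity we may also assume that $\gamma_z(a-\eta)$ and $\gamma_z(b+\eta)$ lie outside $M$.

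For a unit covector $w$, let $\ell_w$ be the Jacobi curve along $\gamma_w$ which is vertical at $a-2\eta$. The curve $\ell_z$ is transverse on $[a-\eta,b+\eta]$. By continuity, the same holds for $\ell_w$ when $w$ lies in a compact neighborhood of $z$. If the neighborhood is small, this interval contains the maximal interval about $0$ on which $\gamma_w$ stays in $M$. The values $\ell_w(t)$, for these $w$ and those $t\in[a-\eta,b+\eta]$ with $\gamma_w(t)\in M$, form a compact set. Finitely many such neighborhoods cover the unit cotangent bundle.
\end{proof}

\subsection{Crossing a thin layer}

The next result allows the coefficient $H_{qq}$ to be very large, provided that it acts for a short time.

\begin{proposition}\label{prop:layer}
Consider a geodesic arc, defined on a compact interval $I$, which lies in one coordinate chart. Suppose that there are $\Lambda,\mu>0$ such that, along the arc,
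\begin{equation}\label{eq:hyp}
\|H_{pp}\|\le\mu,\quad \|H_{qp}\|\le\Lambda,\quad
\int_I\|H_{qq}\|\,\dd t\le\Lambda,\quad |I|\,\Lambda\,(6+9\mu)<1 .
\end{equation}
If a Jacobi curve is transverse at some $t_0\in I$, with $\|B(t_0)\|\le\Lambda$, then it is transverse on all of $I$.
\end{proposition}

\begin{proof}
As long as $\|B\|\le3\Lambda$, integration of \eqref{eq:riccati} from $t_0$ gives
\[
\|B(t)\|\le2\Lambda+|I|\,(6\Lambda^2+9\mu\Lambda^2)<3\Lambda .
\]
So $\|B\|$ never reaches $3\Lambda$, in either direction of time.
\end{proof}

We shall always use this in the same way. A maximal geodesic will consist of a middle part, on which the metric has not been changed, and two short ends. We take a transverse Jacobi curve on the middle part, continue it through the two ends by Proposition~\ref{prop:layer}, and apply Lemma~\ref{lem:sturm}.

\section{Shearing the Collar of a Simple Manifold}\label{sec:shear}

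\subsection{A small vector field that compresses at every point}

This subsection is the only place where the main theorem uses the hypothesis on the dimension.

\begin{lemma}\label{lem:field}
Let $(\Sigma,h)$ be a closed Riemannian manifold of dimension $d\ge2$, and let $A>0$. There is a constant $C$ such that, for all small $\eps>0$, there is a smooth vector field $W$ on $\Sigma$ with these properties:
\begin{enumerate}
\item $|\nabla^jW|\le C\eps^{1-j}$ for $j=0,1,2$;
\item at every point there is a unit vector $u$ with $h(\nabla_uW,u)\le-A$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first define two compactly supported fields on $\R^d$. Choose a smooth function $a$ on $[0,\infty)$ which vanishes near $0$ and on $[2,\infty)$, with $a'\le0$ on $[\frac14,\infty)$ and $a'\le-1$ on $[\frac14,1]$. Put $Y(y)=a(|y|)\,y/|y|^d$. Then $\Div Y=a'(|y|)\,|y|^{1-d}$, so
\[
\Div Y\le0\ \text{ for }|y|\ge\tfrac14,\qquad
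\Div Y\le-1\ \text{ for }\tfrac14\le|y|\le1 .
\]
Choose a smooth function $\Phi$, supported in $\{|y|<\frac12\}$, which equals $y_1y_2$ for $|y|\le\frac14$. Put $Z=(\partial_2\Phi,-\partial_1\Phi,0,\dots,0)$. Then $\Div Z=0$ everywhere, and $Z=(y_1,-y_2,0,\dots,0)$ for $|y|\le\frac14$.

Let $\{x_i\}$ be a maximal $\eps$-separated subset of $\Sigma$. Every point is at distance less than $\eps$ from some $x_i$. By volume comparison, every point is within $2\eps$ of at most $m$ of the $x_i$, where $m$ does not depend on $\eps$. Set
\[
X=Y+\tau Z,\qquad \tau=1+m\sup\|DY\| .
\]
In normal coordinates $y$ at $x_i$, define $W_i(y)=\eps X(y/\eps)$, and extend it by zero. Let $W'=\sum_iW_i$.

On the support of $W_i$ the metric coefficients are $\delta_{jk}+O(\eps^2)$, and the Christoffel symbols are $O(\eps)$ and have bounded derivatives, uniformly in $i$. Hence $W'$ satisfies (1), and $\nabla W_i=DX(y/\eps)+O(\eps^2)$.

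Suppose that $x$ is within $\eps/4$ of some $x_i$. Its distance from every other center is at least $3\eps/4$, so only the $i$-th copy of $Z$ contributes at $x$. If $u$ is the unit vector in the second coordinate direction at $x_i$, evaluated at $x$, then
\[
h(\nabla_uW',u)\le-\tau+m\sup\|DY\|+O(\eps^2)=-1+O(\eps^2).
\]
At any other point $x$, each copy of $X$ has nonpositive Euclidean divergence, and at least one has divergence at most $-1$. Thus $\Div W'\le-1+O(\eps^2)$ at $x$. In both cases, for small $\eps$, some unit vector satisfies $h(\nabla_uW',u)\le-1/(2d)$. Take $W=2dA\,W'$.
\end{proof}

\begin{remark}
For $d=1$ the lemma is false, since the derivative of a function on a circle has mean zero. This agrees with the affirmative answer for surfaces.
\end{remark}

\subsection{The sheared metrics}

From now until the end of Subsection~\ref{sub:main}, $(M,g)$ is a simple manifold of dimension $n\ge3$, and $\Sigma=\partial M$. Let $r$ be minus the distance from $\Sigma$. On a collar $[-r_0,0]\times\Sigma$ we have $g=\dd r^2+h_r$, where $h_r$ is a family of metrics on $\Sigma$. The second fundamental forms of the level sets of $r$ are $S_r=\frac12\partial_rh_r$. If $r_0$ is small, there are constants $c>0$ and $A>1$ such that
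\begin{equation}\label{eq:S}
c\,h_r\le S_r\le(A-1)\,h_r .
\end{equation}

Let $W$ be the field given by Lemma~\ref{lem:field} for $(\Sigma,h_0)$ and $A$. Fix a smooth function $\chi:\R\to[0,1]$, supported in $(-3,-1)$, with $\chi(-2)=1$. Define $g_\eps$ to be $g$ outside the collar. In the collar, define it by requiring that it induce $h_r$ on the level sets of $r$, and that
\[
\nu=\partial_r+\chi(r/\eps)\,W
\]
be their unit normal. In coordinates $x$ on $\Sigma$,
\begin{equation}\label{eq:metric}
g_\eps=\dd r^2+(h_r)_{ij}\big(\dd x^i-\chi W^i\dd r\big)\big(\dd x^j-\chi W^j\dd r\big).
\end{equation}
This is a smooth metric on $M$, equal to $g$ outside $\{-3\eps<r<-\eps\}$. It has the same volume form as $g$. Moreover,
\begin{equation}\label{eq:close}
\|g_\eps-g\|_{C^0}=O(\eps),\qquad \|g_\eps-g\|_{C^1}=O(1).
\end{equation}
All implied constants are independent of $\eps$.

\begin{proposition}\label{prop:barrier}
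For small $\eps$, the domain $K_\eps=M\setminus\{r>-2\eps\}$ is a barrier for $g_\eps$.
\end{proposition}

\begin{proof}
The domain is diffeomorphic to $M$, so its interior is connected. The second fundamental form of a level set of $r$ is the restriction of $\frac12\mathcal L_\nu g_\eps$, where $\mathcal L$ denotes the Lie derivative. Hence
\[
\II=S_r+\tfrac12\chi(r/\eps)\,\mathcal L_Wh_r .
\]
At $r=-2\eps$ we have $\chi=1$, and $h_r-h_0=O(\eps)$ in $C^1(\Sigma)$. For the vector $u$ of Lemma~\ref{lem:field}, this and \eqref{eq:S} give
\[
\II(u,u)\le(A-1)+h_0(\nabla_uW,u)+O(\eps)\le-1+O(\eps).\qedhere
\]
\end{proof}

\subsection{Geodesics in the layer}

Write a covector in the collar as $p_r\,\dd r+\xi$, with $\xi\in T^*\Sigma$. The Hamiltonian of $g_\eps$ is
\begin{equation}\label{eq:H}
H=\tfrac12v^2+\tfrac12|\xi|^2_{h_r},\qquad v=p_r+\chi(r/\eps)\,\xi(W).
\end{equation}
Along a geodesic we have $v^2+|\xi|_{h_r}^2=1$ and
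\begin{equation}\label{eq:ham}
\dot r=v,\qquad
\dot p_r=S_r(\xi^\sharp,\xi^\sharp)-v\,\eps^{-1}\chi'(r/\eps)\,\xi(W).
\end{equation}
Proposition~\ref{prop:barrier} shows that $r$ is not convex along geodesics. However, $\nabla W$ does not appear in the equation for $p_r$, and we shall see that $p_r$ is monotone while it is small.

Let $L_\eps=\{-4\eps\le r\le0\}$, which we call the \emph{layer}.

\begin{proposition}\label{prop:geod}
There is a constant $C$ such that the following holds for small $\eps$.
\begin{enumerate}
\item Every $g_\eps$-geodesic $\gamma:I\to L_\eps$ satisfies
\[
|I|\le C\sqrt\eps,\qquad \int_I|v|\,\dd t\le C\eps .
\]
\item Every maximal $g_\eps$-geodesic has finite length, and the instants at which it lies outside $L_\eps$ form an interval, possibly empty.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $|W|=O(\eps)$, formulas \eqref{eq:S}, \eqref{eq:H} and \eqref{eq:ham} give a constant $C_1$ such that, throughout the collar,
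\[
|p_r-\dot r|\le C_1\eps,\qquad \dot p_r\ge c\,(1-v^2)-C_1|v| .
\]
So there is $\alpha>0$, independent of $\eps$, such that for small $\eps$ we have $\dot p_r\ge c/2$ whenever $|p_r|\le\alpha$. Consequently, while the geodesic stays in the collar,
\begin{equation}\label{eq:mono}
p_r(t_0)\ge0\quad\Longrightarrow\quad
p_r(t)\ge\min\{\alpha,\tfrac c2(t-t_0)\}\ \text{ for }t\ge t_0 .
\end{equation}

(1) We may assume that $I$ is compact. By \eqref{eq:mono}, it splits into an initial interval on which $p_r\le0$ and a final one on which $p_r\ge0$. Reversing time exchanges the two, so it suffices to treat an interval $[t_0,t_0+s]$ on which $p_r\ge0$. Since $r$ varies by at most $4\eps$,
\begin{equation}\label{eq:int}
\int_{t_0}^{t_0+s'}p_r\,\dd t\le4\eps+C_1\eps s'\qquad(0\le s'\le s).
\end{equation}
Put $s_0=\min\{1,2\alpha/c\}$. For $s'=\min\{s,s_0\}$, formulas \eqref{eq:mono} and \eqref{eq:int} give $\frac c4s'^2\le(4+C_1)\eps$. For small $\eps$ this forces $s'<s_0$, and so $s=s'=O(\sqrt\eps)$. Finally, $|v|\le p_r+C_1\eps$, so \eqref{eq:int} gives the bound on the integral.

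(2) Outside $L_\eps$ the curve is a geodesic of $g$, so it reaches $L_\eps$ in finite time in both directions. Suppose that it enters $L_\eps$ at $t_0$. Then $p_r(t_0)=\dot r(t_0)\ge0$, and by \eqref{eq:mono} we have $p_r>0$ afterwards. Since $\dot r=p_r$ wherever $r\le-3\eps$, the geodesic cannot come back to the level $r=-4\eps$. So it remains in $L_\eps$, and by (1) it reaches $\partial M$. The same argument applies backwards in time. A geodesic that never leaves $L_\eps$ has finite length by (1).
\end{proof}

\section{Applications: Simple Metrics without Convex Functions}\label{sec:appl}

\subsection{The main theorem}\label{sub:main}

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a simple manifold of dimension $n\ge3$. For all small $\eps>0$, the metric $g_\eps$ of \eqref{eq:metric} has the following properties.
\begin{enumerate}
\item It is simple.
\item Every convex function on $(M,g_\eps)$ is constant on $K_\eps$. In particular, there is no strictly convex function.
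\item Every convex foliation of $(M,g_\eps)$ sweeps a subset of the collar $\{r>-2\eps\}$. In particular, the foliation condition fails.
\end{enumerate}
Moreover, $g_\eps=g$ near $\partial M$ and outside a collar of width $3\eps$, and $g_\eps\to g$ in $C^{0,\beta}$ for every $\beta<1$.
\end{theorem}

\begin{proof}
Statements (2) and (3) follow from Proposition~\ref{prop:barrier} and Lemma~\ref{lem:barrier}. The convergence follows from \eqref{eq:close} by interpolation. The boundary is strictly convex because the metric is unchanged near it, and maximal geodesics have finite length by Proposition~\ref{prop:geod}. It remains to exclude conjugate points.

Fix finitely many charts of $\Sigma$, and a compact subset of the domain of each, such that the interiors of these subsets cover $\Sigma$. By Proposition~\ref{prop:geod}, a geodesic arc $\gamma:I\to L_\eps$ has length $O(\sqrt\eps)$. For small $\eps$, its projection to $\Sigma$ therefore lies in one of these compact subsets. We use the corresponding coordinates $q=(r,x)$.

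The derivatives of order $j\le2$ of $\chi(r/\eps)W(x)$ with respect to $q$ are $O(\eps^{1-j})$. Along the arc, the function $v$ of \eqref{eq:H} thus satisfies
\[
v_p,\ v_q,\ v_{qp}=O(1),\qquad v_{qq}=O(\eps^{-1}).
\]
It follows that $H_{pp}$ and $H_{qp}$ are bounded, and that
\[
H_{qq}=v_q\otimes v_q+v\,v_{qq}+O(1)=O\big(1+|v|/\eps\big).
\]
The only large term carries the factor $v=\dot r$. By Proposition~\ref{prop:geod},
\[
\int_I\|H_{qq}\|\,\dd t=O(1).
\]
So the first three conditions in \eqref{eq:hyp} hold with $\mu$ and $\Lambda$ independent of $\eps$ and of the arc. Increase $\Lambda$ so that it also bounds the matrices, in our charts, of the Lagrangians in the compact set $\mathcal K$ given by Lemma~\ref{lem:uniform} for $g$. Since $|I|=O(\sqrt\eps)$, the last condition in \eqref{eq:hyp} holds for small $\eps$.

Now let $\gamma:[a,b]\to M$ be a maximal geodesic of $g_\eps$. If it lies in $L_\eps$, apply Proposition~\ref{prop:layer} to the Jacobi curve with $B(a)=0$. Otherwise it lies outside $L_\eps$ exactly on an interval $(t_1,t_2)$. Since $g_\eps=g$ near $\gamma([t_1,t_2])$, this part carries a Jacobi curve with values in $\mathcal K$. By Proposition~\ref{prop:layer}, the continuation of that curve is transverse on $[a,t_1]$ and on $[t_2,b]$. In both cases Lemma~\ref{lem:sturm} shows that $\gamma$ has no conjugate points.
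\end{proof}

\begin{corollary}
Consider the simple metrics on a ball of dimension $n\ge3$. Those which admit no strictly convex function and violate the foliation condition contain a subset that is open in the $C^2$ topology and dense in the $C^{0,\beta}$ topology for every $\beta<1$. They are not dense in the $C^1$ topology.
\end{corollary}

\begin{proof}
Take the simple metrics that have a barrier. A barrier remains one under $C^1$-small changes of the metric, and it is well known that simplicity is $C^2$-open. Density is given by Theorem~\ref{thm:main} and Proposition~\ref{prop:barrier}. Finally, the function $|x|^2$ is strictly convex for every metric $C^1$-close to the Euclidean one.
\end{proof}

\subsection{Closed manifolds without conjugate points}

We use the following extension theorem of Chen, Erchenko and Gogolev \cite{CEG}. Suppose that a compact Riemannian manifold has no conjugate points, that its trapped set is hyperbolic (possibly empty), and that each boundary component is a strictly convex sphere. Then it embeds isometrically, with codimension zero, in a closed manifold whose geodesic flow is Anosov. Recall that such a closed manifold has no conjugate points \cite{Kl}, and that its geodesic flow is ergodic \cite{An}.

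\begin{corollary}\label{cor:anosov}
For every $n\ge3$ there is a closed Riemannian $n$-manifold with Anosov geodesic flow, hence without conjugate points, such that every convex function on its universal cover is constant.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to the Euclidean ball, and embed the resulting simple manifold in a closed Anosov manifold. Let $f$ be convex on the universal cover. The ball lifts isometrically, so $f$ is constant on each lift of $K_\eps$, by Lemma~\ref{lem:barrier}.

By ergodicity, almost every geodesic meets the interior of $K_\eps$ at arbitrarily large positive and negative times. Along a lift of such a geodesic, $f$ is a convex function on $\R$ whose slope vanishes at arbitrarily large positive and negative times, so it is constant. By continuity $f$ is constant along every geodesic, and hence constant.
\end{proof}

\section{Conformally Flat Examples}\label{sec:conf}

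We now use Proposition~\ref{prop:layer} with a large value of $\Lambda$. This gives examples conformal to the Euclidean metric $g_0$, which is the case of isotropic sound speeds. They contain obstructions to convexity of a stronger kind.

\subsection{Perturbations supported near a sparse set}

In this section distances are Euclidean, and $N_\delta$ denotes the closed $\delta$-neighborhood of a set $N\subset\R^n$.

\begin{definition}
A compact set $N\subset S^{n-1}$ is \emph{$(L,\delta)$-sparse} if every straight segment of length at most $L\sqrt\delta$ meets $N_{L\delta}$ in a set of length at most $\sqrt\delta/L$.
\end{definition}

\begin{proposition}\label{prop:conf}
Let $C_0\ge1$ and $L=1000\,C_0$. There is $\delta_0>0$ with the following property. Suppose that $\delta\le\delta_0$, that $N$ is $(L,\delta)$-sparse, and that $\varphi$ is a smooth function which vanishes outside $N_\delta$ and satisfies
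\begin{equation}\label{eq:phi}
\|D^j\varphi\|\le C_0\,\delta^{1-j}\qquad(j=0,1,2).
\end{equation}
Then $e^{2\varphi}g_0$ is a simple metric on the ball $\{|x|\le1+2\delta\}$.
\end{proposition}

\begin{proof}
The metric is Euclidean near the boundary. Take $\delta_0$ so small that $\frac12\le e^{-2\varphi}\le2$. The Hamiltonian is $H=\frac12e^{-2\varphi}|p|^2$, and geodesics satisfy
\begin{equation}\label{eq:confgeo}
\dot x=e^{-2\varphi}p,\qquad \dot p=D\varphi,\qquad |p|=e^\varphi .
\end{equation}
In particular, $|\ddot x|\le6C_0$.

On an interval $I$ of length at most $12\sqrt\delta$, a geodesic therefore stays within $432\,C_0\delta$ of the uniform straight motion with the same initial position and velocity. The speed of this motion lies between $\frac12$ and $2$. By sparseness,
\begin{equation}\label{eq:time}
\big|\{t\in I:x(t)\in N_\delta\}\big|\le2\sqrt\delta/L .
\end{equation}
Put $F=\langle x,p\rangle$. Then $\dot F=1+\langle x,D\varphi\rangle$ and $\frac{\dd}{\dd t}\frac12|x|^2=e^{-2\varphi}F$. By \eqref{eq:time},
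\begin{equation}\label{eq:F}
|F(t_0+s)-F(t_0)-s|\le\sqrt\delta\qquad\text{for }|s|\le12\sqrt\delta .
\end{equation}

Consider the shell $\{1-2\delta\le|x|\le1+2\delta\}$, on which $\frac12|x|^2$ varies by $4\delta$. We claim that every geodesic arc in the shell has length less than $12\sqrt\delta$. Otherwise, let $t_0$ be the midpoint of an arc of that length. Reversing time if necessary, assume that $F(t_0)\ge0$. By \eqref{eq:F}, the increase of $\frac12|x|^2$ on the second half of the arc is at least
\[
2\int_0^{\sqrt\delta}(s-\sqrt\delta)\,\dd s
+\frac12\int_{\sqrt\delta}^{6\sqrt\delta}(s-\sqrt\delta)\,\dd s=\frac{21}4\,\delta>4\delta .
\]
This proves the claim.

A geodesic that enters the shell from inside is a straight line until it reaches $|x|=1-\delta$. At that instant $F>0$ and
\[
F^2\ge(1-\delta)^2-(1-2\delta)^2>\delta .
\]
By \eqref{eq:F} and the claim, $F$ stays positive until the geodesic reaches the boundary. So every maximal geodesic either lies in the shell, or consists of a straight middle part and two ends in the shell. In particular, it has finite length.

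Along an arc in the shell,
\[
\|H_{pp}\|\le2,\qquad \|H_{qp}\|\le3C_0,\qquad H_{qq}=2D\varphi\otimes D\varphi-D^2\varphi .
\]
By \eqref{eq:time}, for small $\delta_0$ the first three conditions in \eqref{eq:hyp} hold with $\mu=2$ and $\Lambda=3C_0/(L\sqrt\delta)$. The last one holds because
\[
12\sqrt\delta\cdot\Lambda\cdot24=864\,C_0/L<1 .
\]
On the middle part, $B=0$ solves \eqref{eq:riccati}; if there is no middle part, start from $B=0$ at any instant. Proposition~\ref{prop:layer} and Lemma~\ref{lem:sturm} show that there are no conjugate points.
\end{proof}

\subsection{A closed geodesic net}

A \emph{closed geodesic net} is a nonempty finite embedded graph whose edges $e$ are geodesics, with weights $w_e>0$, such that at each vertex the outgoing unit tangents $u_e$ satisfy $\sum w_eu_e=0$. Integration by parts gives
\[
\sum_ew_e\int_eg(\nabla_{\dot e}X,\dot e)=0
\]
for every vector field $X$. So no vector field has positive definite symmetrized derivative along the net. In particular, there is no strictly convex function near it.

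\begin{lemma}\label{lem:net}
For every $L\ge1$ there are arbitrarily small $\delta>0$ such that the round sphere $S^2\subset S^{n-1}$ has a closed geodesic net which is $(L,\delta)$-sparse.
\end{lemma}

\begin{proof}
Let $\eps$ be small and put $\delta=(6L\eps)^2$. Implied constants may depend on $L$, but not on $\eps$. Let $\{z_i\}$ be a maximal $\eps$-separated subset of $S^2$, and let $D_i$ be the set of points of $S^2$ within $\eps/4$ of $z_i$. Call a pair $\{i,j\}$ \emph{short} if $|z_i-z_j|\le3\eps$.

We choose points $p_i\in D_i$ so that the unit vectors $\nu_{ij}=(p_i-p_j)/|p_i-p_j|$ satisfy
\begin{equation}\label{eq:generic}
|\nu_{ij}\times\nu_{kl}|\ge\theta
\end{equation}
whenever $\{i,j\}$ and $\{k,l\}$ are distinct short pairs and $z_i,z_j,z_k,z_l$ are within $20L^2\eps$ of one another. Here $\theta>0$ will depend only on $L$. Choose the points in order. There are $O(1)$ conditions in which $i$ is the largest index. If $i$ occurs in only one of the two pairs, the condition excludes only points within $4\theta\eps$ of a straight line. If $i$ occurs in both, say in $\{i,j\}$ and $\{i,k\}$, it excludes only points within $32\theta\eps$ of the line through $p_j$ and $p_k$, because $|p_j-p_k|\ge\eps/2$. So the excluded part of $D_i$ has area $O(\theta\eps^2)$, and for small $\theta$ it is not all of $D_i$.

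Let $N$ be the union of the edges of the Voronoi diagram of $\{p_i\}$ in $S^2$. The edge between the cells of $p_i$ and $p_j$ is an arc of the great circle orthogonal to $\nu_{ij}$. Give it the weight $|p_i-p_j|$. At a vertex, the nearest points $p_i$ form a convex plane polygon, and the edges leave in the directions of the outer normals of its sides. These normals, weighted by the lengths of the sides, sum to zero. So $N$ is a closed geodesic net. Each edge lies within $5\eps/4$ of the two corresponding points, so it has diameter at most $5\eps/2$, and its pair is short.

Let $\sigma$ be a segment of length at most $L\sqrt\delta=6L^2\eps$, with unit direction $e$. We may assume that it comes within $L\delta$ of a point $x_0\in N$. Only $O(1)$ edges come within $L\delta$ of $\sigma$, and the corresponding points $z_i$ are within $10L^2\eps$ of $x_0$. Let $T=T_{x_0}S^2$. These edges lie within $O(\eps^2)$ of the plane $x_0+T$, and their vectors $\nu_{ij}$ lie within $O(\eps)$ of $T$. Let $e_T$ be the orthogonal projection of $e$ to $T$.

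If $|e_T|\le\frac12$, then $\sigma\cap N_{L\delta}$ has length $O(\eps^2)$. Suppose that $|e_T|>\frac12$. If $|\langle e,\nu_{ij}\rangle|<\theta/10$, then the sine of the angle between $\nu_{ij}$ and the line in $T$ orthogonal to $e_T$ is at most $\theta/5+O(\eps)$. By \eqref{eq:generic}, this happens for at most one of our edges. That edge contributes at most $5\eps/2+2L\delta$ to the length of $\sigma\cap N_{L\delta}$. Each other edge lies in the hyperplane $\nu_{ij}^\perp$, and so contributes at most $20L\delta/\theta=O(\eps^2)$. In both cases, for small $\eps$, the total is at most $6\eps=\sqrt\delta/L$.
\end{proof}

\begin{theorem}\label{thm:net}
For every $n\ge3$ there is a simple metric on a ball in $\R^n$, conformal to the Euclidean metric, which contains a closed geodesic net.
\end{theorem}

\begin{proof}
For a compact set $N\subset S^{n-1}$, let $b$ be the indicator function of $N_{\delta/2}$, mollified at scale $\delta/4$. Put $\varphi=(1-|x|)\,b(x)$. This function vanishes outside $N_\delta$ and satisfies \eqref{eq:phi}, with $C_0$ depending only on $n$. Take $L=1000\,C_0$, and take $N$ and $\delta\le\delta_0$ from Lemma~\ref{lem:net}. By Proposition~\ref{prop:conf}, the metric $e^{2\varphi}g_0$ is simple.

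On $N$ we have $\varphi=0$ and $D\varphi=-x$. An arc of a great circle satisfies $\ddot x=-x$, so the edges of $N$ solve \eqref{eq:confgeo}. The balancing condition is unchanged, since the metric equals $g_0$ at the vertices.
\end{proof}

\subsection{A closed minimal surface}

We use Schoen's gyroid $G\subset\R^3$. It is a properly embedded minimal surface, invariant under a cubic lattice, which contains no straight line \cite{Sc,GW}. We scale it to be invariant under $\Gamma=(2\pi/\sqrt3)\Z^3$.

\begin{theorem}\label{thm:minimal}
For every $n\ge6$ there is a simple metric on a ball in $\R^n$, conformal to the Euclidean metric, which contains a closed embedded minimal surface.
\end{theorem}

\begin{proof}
The map
\[
\iota(s)=\tfrac1{\sqrt3}\big(e^{i\sqrt3s_1},e^{i\sqrt3s_2},e^{i\sqrt3s_3}\big)
\]
embeds the flat torus $\R^3/\Gamma$ isometrically in $S^5\subset S^{n-1}$. Let $1/\eps$ be a large integer, and put $N=\iota(\eps G)$ and $\delta=\eps^2$. Then $N$ is a closed embedded surface, minimal in the torus. For any $x_\eps\in N$, the surfaces $\eps^{-1}(N-x_\eps)$ converge along a subsequence, smoothly on compact sets, to a congruent copy of $G$ in $\R^n$.

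For each fixed $L$, the set $N$ is $(L,\delta)$-sparse when $\eps$ is small. Otherwise, after rescaling by $\eps^{-1}$, we would have segments of length at most $L$ with a subset of length at least $1/L$ lying within $L\eps$ of the rescaled surface. A limit segment would meet a copy of $G$ in a set of length at least $1/L$. Since $G$ is real analytic and closed, it would contain a straight line.

By the same convergence, the nearest point projection $\pi$ onto $N$ is smooth on a neighborhood of $N$ of radius comparable to $\eps$, and $\|D^j\pi\|=O(\eps^{1-j})$ for $j=1,2$. Let $\mathbf m$ be the mean curvature vector of $N$ in $\R^n$, that is, half the trace of its second fundamental form. Since $N$ is minimal in the torus, $\mathbf m$ is half the trace over $TN$ of the second fundamental form of $\iota$. It is therefore a fixed smooth function of the point and the tangent plane, and $\|D^j(\mathbf m\circ\pi)\|=O(\eps^{-j})$ for $j=0,1,2$.

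Fix a smooth function $\psi$ equal to $1$ near $0$ and to $0$ on $[1,\infty)$. With $y=x-\pi(x)$, put
\[
\varphi(x)=\psi(|y|/\delta)\,\big\langle\mathbf m(\pi(x)),y\big\rangle ,
\]
extended by zero outside $N_\delta$. Since $\delta\le\eps$, the bounds \eqref{eq:phi} hold with $C_0$ independent of $\eps$. By Proposition~\ref{prop:conf}, the metric $e^{2\varphi}g_0$ is simple for small $\eps$. The mean curvature vector of $N$ in this metric is $e^{-2\varphi}\big(\mathbf m-(D\varphi)^\perp\big)$. It vanishes, because $D\varphi=\mathbf m$ on $N$.
\end{proof}

\begin{corollary}
For every $n\ge6$ there is a nonconstant, null-homotopic harmonic map from a closed surface to a closed $n$-manifold without conjugate points.
\end{corollary}

\begin{proof}
Embed the ball of Theorem~\ref{thm:minimal} in a closed Anosov manifold by \cite{CEG}. The inclusion of the minimal surface, with its induced metric, is harmonic, and its image lies in the ball.
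\end{proof}

\begin{remark}
We do not know whether a simple manifold of dimension $3$, $4$ or $5$ can contain a closed minimal surface.
\end{remark}

\end{document}
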